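\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sa}{\mathsf a}
\newcommand{\PHI}{\mathrm{PHI}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Doubling and the parabolic Harnack inequality]{Doubling characterizes the spaces that carry a time-dependent parabolic Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-compact manifold of bounded geometry, or an infinite graph of bounded degree, is metrically doubling if and only if an arbitrarily small, smooth, time-dependent change of its metric and measure makes the heat equation satisfy the scale-invariant parabolic Harnack inequality. No Poincar\'e inequality is involved. We also determine exactly which unbounded complete geodesic spaces, and which space-time scalings, admit a time-inhomogeneous diffusion with a parabolic Harnack inequality.
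\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper determines the geometries on which a time-dependent heat equation can satisfy the scale-invariant parabolic Harnack inequality.

For the heat equation of a fixed Riemannian manifold the answer is the theorem of Grigor'yan \cite{Gri} and Saloff-Coste \cite{SC}: the Harnack inequality is equivalent to volume doubling together with the Poincar\'e inequality. Sturm \cite{Stu} carried this to symmetric Dirichlet spaces and Delmotte \cite{Del} to graphs. For the space-time scaling $t\sim r^\beta$ of fractals there is a similar characterization \cite{BBK}, and symmetry forces $\beta\ge2$ \cite[Lemma 4.7]{KM}.

Lierl and Saloff-Coste \cite{LSC} showed that doubling and Poincar\'e remain sufficient for a large class of time-dependent non-symmetric forms. Their inequality holds at all scales when there are no lower order terms, and up to any fixed scale otherwise. They state a converse only in the symmetric time-independent case. It is natural to ask what the Harnack inequality for a time-dependent form says about the space.

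We show that it implies the metric doubling property and nothing more. Let $X$ be a doubling non-compact manifold of bounded geometry. Then there are smooth coefficients $m_t$ and $\sa_t$, as close as we like to $1$ and to the identity in any $C^q$ norm, such that
\[
 m_t\,\partial_tu=\dv(\sa_t\nabla u)
\]
satisfies the classical parabolic Harnack inequality at all scales. The same is true on graphs. This covers spaces with several ends, trees and fractal graphs, on which the Poincar\'e inequality fails and no time-independent bounded perturbation can help. The scaling $t\sim r^2$ can moreover be replaced, at large scales, by $t\sim r^\beta$ for any $\beta>1$. On geodesic spaces without any smooth structure we obtain a complete classification: a diffusion with the Harnack inequality for the scaling $t\sim\Psi(r)$ exists if and only if the space is doubling and $\Psi$ has lower growth exponent greater than $1$.

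The main results are Theorems \ref{thm:small} and \ref{thm:geodesic}. Gaussian estimates are given in Section \ref{sec:kernel}. The proof builds the equation one scale at a time. The motion at each scale is steered by the motion at the scale below, and a fixed point argument prevents the constants from deteriorating. The construction is described in Section \ref{sec:controls}, and its longer proofs are in Section \ref{sec:proofs}. Section \ref{sec:appendix} discusses earlier work and the origin of the ideas that we use.

\section{Framework}

\subsection{Spaces and scale functions}

Throughout, $(X,d)$ is of one of the following types.
\begin{enumerate}
\item[(S)] An unbounded complete geodesic metric space.
\item[(M)] A complete, connected, non-compact Riemannian manifold of bounded geometry, with volume $\mu$. That is, the injectivity radius is positive and the curvature and each of its covariant derivatives are bounded.
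\item[(G)] An infinite connected graph of bounded degree, with counting measure $\mu$. Paths and auxiliary points are taken in the metric graph with edges of length $1$. Functions and processes live on the vertices.
\end{enumerate}
Balls are open. The space is \emph{doubling} if every ball can be covered by a bounded number of balls of half the radius. A set is \emph{$s$-separated} if its points are at mutual distance at least $s$, and \emph{$s$-dense} if every point is within distance $s$ of it. For a doubling space of type (M) or (G) there is $D$ such that
\begin{equation}\label{eq:poly}
 \mu(B(x,1))\ge c,\qquad \mu(B(x,r))\le C(1+r)^D .
\end{equation}

A \emph{scale function} is an increasing homeomorphism $\Psi$ of $[0,\infty)$ with $\Psi(2r)\le C\Psi(r)$. It is \emph{superlinear} if there are $\beta>1$ and $c>0$ such that
\[
 \Psi(R)/\Psi(r)\ge c\,(R/r)^{\beta},\qquad 0<r\le R .
\]

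\subsection{Processes and caloric functions}

A \emph{process} $(Z_t,\PP_{t,z})$ is a conservative, time-inhomogeneous, strong Markov process with right-continuous paths, which can be started at any $(t,z)\in\R\times X$. It is a \emph{diffusion} if its paths are continuous. We write $P_{t,t'}$ for its transition kernel, and $P^B_{t,t'}$ for the kernel killed on leaving $B$. The \emph{range} of $Z$ on $[t,t']$ is $\sup_{t\le v\le t'}d(Z_t,Z_v)$. Total variation distance is normalized to be at most $1$.

A Borel function $u$ on a cylinder $Q=I\times B$ is \emph{caloric} if, for every cylinder $Q'$ with closure in $Q$, it is bounded on $\overline{Q'}$ and satisfies $u(t,z)=\EE_{t,z}u(\tau,Z_\tau)$ on $Q'$. Here $\tau$ is the exit time of $(t,Z_t)$ from $Q'$. In case (G), $u$ is also defined at the neighbors of $B$, and boundedness and sign conditions include these. If $u\ge0$ is caloric, then
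\begin{equation}\label{eq:supermean}
 u(t,z)\ge\int u(t',y)\,P^{B'}_{t,t'}(z,dy)
\end{equation}
whenever $[t,t']\times\overline{B'}\subset Q$.

\begin{definition}
A process satisfies the \emph{parabolic Harnack inequality} $\PHI(\Psi)$ if there is $H$ with the following property. For all $a\in\R$, $x\in X$ and $r>0$ (with $r\ge1$ in case {\rm(G)}), every non-negative caloric function $u$ on $(a-4\Psi(r),a+4\Psi(r))\times B(x,4r)$ satisfies
\[
 \sup_{Q_{\rm late}}u\le H\inf_{Q_{\rm early}}u ,
\]
where
\begin{align*}
 Q_{\rm late}&=(a+\Psi(r),a+2\Psi(r))\times B(x,r),\\
 Q_{\rm early}&=(a-2\Psi(r),a-\Psi(r))\times B(x,r).
\end{align*}
\end{definition}

Caloric functions solve the backward equation $\partial_tu+L_tu=0$. Reversing time gives the usual Harnack inequality for $\partial_tu=L_{-t}u$. The class of operators introduced next is invariant under this reversal.

\subsection{Perturbations of the heat equation}

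In case (M), let $m_t$ be a smooth positive function and $\sa_t$ a smooth field of positive symmetric endomorphisms of the tangent bundle. Set
\[
 L_tf=m_t^{-1}\dv(\sa_t\nabla f).
\]
This is the Laplacian of a weighted manifold with time-dependent metric and with measure $m_t\mu$. In case (G) we use the same formula, with symmetric conductances $\sa_t(x,y)$ and $\dv(\sa_t\nabla f)(x)=\sum_{y\sim x}\sa_t(x,y)(f(y)-f(x))$.

For $\epsilon\le1/2$ and $q\ge2$, we call $L_t$ an \emph{$(\epsilon,q)$-perturbation} if $m_t-1$, $\sa_t-I$ and their derivatives in space and time up to order $q$ are bounded by $\epsilon$, and all higher derivatives are bounded. On graphs only time derivatives are taken. The caloric functions of the associated process are the classical solutions.

We use four standard facts, with constants that are uniform over all such perturbations.
\begin{enumerate}
\item[(L1)] The range on an interval of length $T$ exceeds $C_0T+r$ with probability at most $C_0e^{-r}$.
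\item[(L2)] If $u\ge0$ is caloric on $(t-2,t+1)\times X$, then $u(t,z)\le C_0u(t-1,y)$ whenever $d(y,z)<1$.
\item[(L3)] Given $R$ and $\Lambda$, there is $c>0$ such that
\[
 P^{B(x,3r)}_{t,t'}(z,E)\ge c\,\mu(E)/\mu(B(x,r))
\]
for $r\le R$, $r^2/\Lambda\le t'-t\le\Lambda r^2$, $z\in B(x,2r)$ and $E\subset B(x,5r/2)$. In case (G) we require $r\ge1$.
\item[(L4)] The law of the process depends weakly continuously on the coefficients, for locally uniform convergence of the coefficients and their first derivatives.
\end{enumerate}
On graphs these are elementary. On manifolds, (L1) follows by applying $L_t$ to the exponential of a smoothed distance function. The facts (L2) and (L3) come from the local Harnack inequality \cite{AS,LSC}, and (L4) is the stability of well-posed martingale problems \cite{SV}.

\section{Time-dependent controls}\label{sec:controls}

In this section $X$ is doubling. A \emph{control} of duration $T$ is a choice of generator on $[0,T]$. In cases (M) and (G) it is an $(\epsilon,q)$-perturbation which equals the unperturbed Laplacian near $0$ and $T$. In case (S) it consists of jump rates on the discrete set $V_0$ defined below, with jumps of length at most $6s_0$. In all cases controls can be concatenated.

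\subsection{Nets and bridges}

Given a constant $K\ge120$, to be chosen later, set
\begin{equation}\label{eq:constants}
 \omega=\frac1{20K^2},\quad \zeta=\frac\omega{10K},\quad n=\lceil5/\zeta\rceil,\quad M=n+5,\quad W=4KM .
\end{equation}
Let $s_0,s_1,\dots$ be lengths with $\lambda_k:=s_k/s_{k-1}\ge2$. Let $V_0$ be a maximal $s_0$-separated subset of $X$; in case (G) we take $s_0\ge1$ and choose among the vertices. Let $V_k$ be a maximal $s_k$-separated subset of $V_{k-1}$. Then $V_k$ is $2s_k$-dense. Its points are the \emph{nodes} of level $k$. At level $k$, a point is \emph{near} a node if it is within distance $\zeta s_k$ of it.

Two distinct nodes $x,y\in V_k$ are \emph{adjacent} if there is a path of length at most $5s_k$ which starts at distance $\omega s_k$ from $x$, ends at distance $\omega s_k$ from $y$, and stays at distance at least $\omega s_k$ from $V_k$. For each directed edge $e=(x,y)$ we fix such a \emph{bridge} $b_e:[0,1]\to X$, with constant speed. We call $x$ the \emph{tail} of $e$. Let $d_k$ be the resulting graph distance on $V_k$.

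\begin{lemma}\label{lem:net}
Nodes at distance at most $5s_k$ are joined by at most $10$ edges. For all $x,y\in V_k$,
\[
 \frac{d(x,y)}{6s_k}\le d_k(x,y)\le\frac{20\,d(x,y)}{s_k}.
\]
The directed edges can be colored with $J$ colors, where $J$ depends only on the doubling constant, so that distinct edges of the same color have tails at distance at least $20s_k$.
\end{lemma}

\begin{proof}
Write $s=s_k$. Adjacent nodes are within $6s$ of each other. This gives the lower bound and, by doubling, the coloring.

Let $0<d(x,y)\le5s$. Follow a geodesic from $x$ towards $y$ until it first comes within $\omega s$ of a node $x'\ne x$. Then $x'$ is adjacent to $x$, and
\[
 d(x',y)\le d(x,y)-(1-2\omega)s\le d(x,y)-s/2 .
\]
So $y$ is reached in at most $10$ steps. In general, divide a geodesic into $\lceil d(x,y)/s\rceil$ pieces of length at most $s$ and replace the division points by nearest nodes.
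\end{proof}

\subsection{Gates}

An \emph{instruction} of level $k$ is a pair $(j,\theta)$, where $j$ is a color and $\theta$ assigns a number $\theta_e\in[0,1]$ to each edge $e$ of color $j$. The \emph{legal outcomes} for a node $x$ are as follows. If $x$ is not the tail of an edge of color $j$, the only one is $x$. If $x$ is the tail of such an edge $e=(x,y)$, they are $x$ when $\theta_e=0$, $y$ when $\theta_e=1$, and both $x$ and $y$ when $0<\theta_e<1$. Fix $\delta\in(0,1/10)$.

\begin{definition}
A \emph{system of gates} of level $k$ is a family of controls $\Gamma_k(j,\theta)$ of the same duration $T_k$, continuous in $\theta$ for the product topology, with the following properties.
\begin{enumerate}
\item[(G1)] From any point and any starting time in $[0,T_k]$, the range up to time $T_k$ is at most $Ws_k$ with probability at least $1-\delta$.
\item[(G2)] From any point at time $0$, $Z_{T_k}$ is near some node with probability at least $1-\delta$.
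\item[(G3)] From a point near a node $x$ at time $0$, $Z_{T_k}$ is near a legal outcome for $x$ with probability at least $1-\delta$.
\item[(G4)] From two points near the same node at time $0$, the laws of $Z_{T_k}$ are within $\delta$ in total variation.
\end{enumerate}
\end{definition}

Continuity is meant in the sense of (L4), or for each jump rate in case (S). Since jumps are shorter than $Ws_k$, (G1) and the strong Markov property give, within one gate and for $i\ge1$,
\begin{equation}\label{eq:tail}
 \PP(\text{range}>2iWs_k)\le\delta^i .
\end{equation}

These axioms bound only the probability of errors from above. The next lemma produces a lower bound which does not depend on the level.

\begin{lemma}\textbf{\em (Calibration)}\label{lem:calibration}
For each color $j$ there is a gate $\Gamma_k(j,\theta)$ with the following properties. Started near a node $x$, the process ends near $x$ with probability at least $1-5\delta$. If $(x,y)$ has color $j$, it ends near $y$ with probability at least $\delta$.
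\end{lemma}

\begin{proof}
Let $\phi_y:X\to[0,1]$ be continuous, equal to $1$ near $y$, and equal to $0$ outside $B(y,s_k/2)$. For $e=(x,y)$ of color $j$, let $p_e(\theta)=\EE_{0,x}\phi_y(Z_{T_k})$ under $\Gamma_k(j,\theta)$. This is continuous in $\theta$. By (G3), $p_e\le\delta$ if $\theta_e=0$, and $p_e\ge1-\delta$ if $\theta_e=1$. By the Schauder--Tychonoff theorem, the map
\[
 \theta\longmapsto\big(0\vee(\theta_e+3\delta-p_e(\theta))\wedge1\big)_e
\]
has a fixed point. The two bounds exclude $\theta_e\in\{0,1\}$ there, so $p_e(\theta)=3\delta$ for every $e$. By (G4), $\EE_{0,z}\phi_y(Z_{T_k})\in[2\delta,4\delta]$ for all $z$ near $x$. Now (G3) shows that the probability of ending near $y$ lies in $[\delta,4\delta]$, and both claims follow. If $x$ is not a tail, (G3) suffices.
\end{proof}

We fix one such \emph{calibrated gate} for each color.

\begin{definition}
A \emph{round} of level $k$ is the concatenation of
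\begin{enumerate}
\item the \emph{idle gate} $\Gamma_k(1,0)$;
\item $J$ \emph{working gates}, one of each color, with arbitrary parameters;
\item $J+1$ repetitions of the sequence of the $J$ calibrated gates.
\end{enumerate}
It consists of $J_*=(J+1)^2$ gates.
\end{definition}

\begin{lemma}\textbf{\em (Steering)}\label{lem:steer}
Let $d_k(x,y)\le1$. In any round of level $k$, the process started near $x$ ends near $y$ and has range at most $4J_*Ws_k$, with probability at least $(\delta/2)^{J_*}$.
\end{lemma}

\begin{proof}
We require each gate to have range at most $4Ws_k$, and the first $J+1$ gates to have legal outcomes. The process is then near a node $x'$ with $d_k(x',y)\le J+1$. Choose a shortest path from $x'$ to $y$. In the $i$th repetition, we require the process to cross the $i$th edge, if there is one, at the gate of its color, and to stay at its node in all other gates. By Lemma \ref{lem:calibration} and \eqref{eq:tail}, the requirement on each gate has conditional probability at least $\delta-\delta^2\ge\delta/2$.
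\end{proof}

\subsection{Pulls}

Gates will be assembled from simpler controls, which attract the process to a given set. Write $s=s_k$. A \emph{target} is an $\omega s$-separated set containing $V_k$.

\begin{definition}
A \emph{system of pulls} of level $k$ consists of a control $\Pi(A)$ for each target $A$, and a control $\Pi(j,\theta)$ for each instruction, continuous in $\theta$, such that the following holds.
\begin{enumerate}
\item[(P1)] Under $\Pi(A)$, from any point $z$ and any starting time, with probability at least $1-\delta^{3/2}$ the range is at most $K(d(z,A)+\zeta s)$ and, if the starting time is $0$, the process ends within $\zeta s$ of $A$.
\item[(P2)] Under $\Pi(V_k)$, the final laws from two points near the same node at time $0$ are within $\delta^{3/4}$ in total variation.
\item[(P3)] Under $\Pi(j,\theta)$, from any point and any starting time, with probability at least $1-\delta^{3/2}$ the range is at most $4Ks$ and, if the process starts near a node $x$ at time $0$, it ends
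\begin{itemize}
\item within $2K\omega s$ of $x$ in every case;
\item within $2\zeta s$ of $x$, if $x$ is not the tail of an edge $e$ of color $j$ with $\theta_e>0$;
\item within $2\zeta s$ of $b_e(0)$, if $x$ is the tail of an edge $e$ of color $j$ with $\theta_e=1$.
\end{itemize}
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:gates}
Suppose $M\delta^{1/2}\le1$. For a color $j$, let
\[
 A_i=V_k\cup\{b_e(i/n):e\text{ has color }j\},\qquad 0\le i\le n .
\]
Then the concatenation of the $M$ pulls
\[
 \Pi(V_k),\ \Pi(V_k),\ \Pi(j,\theta),\ \Pi(A_0),\dots,\Pi(A_n),\ \Pi(V_k)
\]
satisfies {\rm(G1)--(G4)}. Different occurrences of a pull may have different durations.
\end{lemma}

\begin{proof}
Each $A_i$ is a target, because bridges keep away from the nodes and bridges of one color are far apart. The events in (P1) and (P3) hold for all the pulls with probability at least $1-M\delta^{3/2}\ge1-\delta$. On this event each pull has range at most $4Ks$, and the last one ends near a node. This gives (G1) and (G2).

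On the same event, (P1) and \eqref{eq:constants} have two consequences.
\begin{enumerate}
\item[(a)] If $\Pi(A)$ starts within $3\zeta s$ of $a\in A$, it ends within $\zeta s$ of $a$. Indeed, it ends within $\zeta s$ of some $a'\in A$ with $d(a,a')\le(4K+4)\zeta s<\omega s$.
\item[(b)] If $\Pi(A)$ starts within $2K\omega s$ of a node $x$, it ends within $\zeta s$ of some $a\in A$ with $d(x,a)\le5K^2\omega s=s/4$.
\end{enumerate}
Start near $x$. By (a), the first two pulls keep the process near $x$. If $x$ is not a tail of color $j$, then (P3) and (a) show that it ends near $x$.

Suppose $e=(x,y)$ has color $j$. By (P3) and (b), after $\Pi(A_0)$ the process is within $\zeta s$ of $x$ or of $b_e(0)$. By (P3) and (a), the first case occurs if $\theta_e=0$ and the second if $\theta_e=1$. In the first case it stays near $x$, by (a). In the second case (a) shows that it follows the points $b_e(i/n)$, since consecutive ones are within $\zeta s$. By (b), the last pull then takes it near $y$. This proves (G3).

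Finally, couple two copies started near $x$ optimally during the first pull. If they have not met and are both still near $x$, couple them optimally during the second. By (P1) and (P2), they fail to meet with probability at most $\delta^{3/2}+2\delta^{3/2}\le\delta$. This proves (G4).
\end{proof}

\subsection{The construction}\label{ssec:construction}

The next two propositions are proved in Section \ref{sec:proofs}.

\begin{proposition}\textbf{\em (From one scale to the next)}\label{prop:step}
Let $N$ be a multiple of $J_*$, let $\delta=(13N)^{-4}$, and suppose $\lambda_k\ge5000W/\zeta$. Given a system of gates of level $k-1$, there is a system of pulls of level $k$ in which each pull is a concatenation of rounds of level $k-1$. The number of rounds in a pull can be any integer between $100\lambda_k$ and $N/J_*$.
\end{proposition}

\begin{proposition}\textbf{\em (The first scale)}\label{prop:base}
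Let $X$ be doubling of type {\rm(M)} or {\rm(G)}, and fix $\epsilon$ and $q$. There is $K\ge120$ such that, for every $\delta>0$ and all sufficiently large $s_0$, there is a system of pulls of level $0$. They all have the same duration and are $(\epsilon,q)$-perturbations.
\end{proposition}

Let $\Psi$ be a superlinear scale function. In cases (M) and (G) take $K$ from Proposition \ref{prop:base}, and in case (S) take $K=120$. For an integer $N$, define the lengths by $\Psi(s_k)=N^k\Psi(s_0)$. Whatever $s_0$ is, we have
\[
 cN^{c}\le\lambda_k\le CN^{1/\beta},\qquad\beta>1 .
\]
We can therefore fix a multiple $N$ of $J_*$, independent of $s_0$, such that for all $k\ge1$
\begin{equation}\label{eq:N}
 \lambda_k\ge5000W/\zeta,\qquad 101MJ_*\lambda_k\le N .
\end{equation}
Put $\delta=(13N)^{-4}$. Then $M\delta^{1/2}\le1$.

We next choose the gates of level $0$. In cases (M) and (G), fix $s_0$ large and use Proposition \ref{prop:base} and Lemma \ref{lem:gates}. In case (S), let $s_0>0$ be arbitrary, take $V_0$ as the state space, and put $T_0=\Psi(s_0)$. Under $\Gamma_0(j,\theta)$ the process jumps along each edge $e$ of color $j$ at rate $\theta_eT_0^{-1}\log(1/\delta)$. At most one jump can occur, and (G1)--(G4) are immediate.

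Proposition \ref{prop:step} and Lemma \ref{lem:gates} now give gates of every level. By \eqref{eq:N}, we can choose the lengths of the $M$ pulls so that each gate of level $k$ consists of exactly $N/J_*$ rounds of level $k-1$. Thus
\[
 T_k=N^kT_0=\frac{T_0}{\Psi(s_0)}\,\Psi(s_k).
\]
The second round in the idle gate of level $k+1$ begins with the idle gate of level $k$. We nest the idle gates in this way. Their time intervals exhaust $\R$, so we obtain one generator defined for all $t\in\R$. \emph{For every $k$, it divides the time axis into rounds of level $k$.} We call the associated process the \emph{controlled process}.

\section{Solutions of the heat equation}

\subsection{A criterion for the Harnack inequality}

Let $\Psi$ be superlinear, and write $Q(t,x,r)=(t-\Psi(r),t+\Psi(r))\times B(x,r)$. Consider the following two conditions, for all $x\in X$ and $r>0$ (with $r\ge1$ in case (G)).
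\begin{enumerate}
\item[(Ov)] There are $c_0>0$, $C_2\ge2$ and $C_3\ge3$ such that, for any two points $(t_i,z_i)\in Q(t,x,r)$, the measures $P^{B(x,C_3r)}_{t_i,\,t+C_2\Psi(r)}(z_i,\cdot)$, $i=1,2$, have a common minorant of mass $c_0$.
\item[(Hit)] There are $c_1,\alpha>0$ such that, for $y,z\in B(x,2r)$, $\Psi(r)\le t'-t\le5\Psi(r)$ and $0<\rho\le r$,
\[
 P^{B(x,3r)}_{t,t'}(z,B(y,\rho))\ge c_1(\rho/r)^\alpha .
\]
\end{enumerate}

\begin{proposition}\label{prop:criterion}
{\rm(Ov)} and {\rm(Hit)} imply $\PHI(\Psi)$.
\end{proposition}

\begin{proof}
Choose $\Lambda\ge2C_3$ with $\Psi(\Lambda r)>C_2\Psi(r)$ for all $r$. Let $u$ be caloric with $0\le u\le1$ on $Q(t,x,\Lambda r)$, and let $\nu$ be the minorant in (Ov). By \eqref{eq:supermean}, $u(t_1,z_1)\ge\int u\,d\nu$ and $1-u(t_2,z_2)\ge\int(1-u)\,d\nu$. Adding these gives, for every bounded caloric function,
\begin{equation}\label{eq:osc}
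 \osc_{Q(t,x,r)}u\le(1-c_0)\osc_{Q(t,x,\Lambda r)}u .
\end{equation}

Now let $u$ be as in the definition of $\PHI(\Psi)$, and let $Q'=(a,a+3\Psi(r))\times B(x,2r)$. On $Q'$ put
\[
 w(t,y)=\sup\{\rho\le r:Q(t,y,\rho)\subset Q'\},\qquad S=\sup_{Q'}w^\alpha u<\infty .
\]
Choose $(t,y)$ at which $w^\alpha u\ge S/2$, and let $\rho=w(t,y)$. There is a constant $c\in(0,1/4)$, depending only on $\Psi$, such that $w\ge c\rho$ on $Q(t,y,c\rho)$. On this cylinder $u\le2c^{-\alpha}u(t,y)$. Applying \eqref{eq:osc} a fixed number of times, we find a constant $c'$ such that $u(t,\cdot)\ge u(t,y)/2$ on $B(y,c'\rho)$. In case (G) this is trivial if $c'\rho\le1$, and otherwise all the radii used exceed $1$.

By (Hit) and \eqref{eq:supermean}, at every point of $Q_{\rm early}$ we have
\[
 u\ge\tfrac12c_1(c'\rho/r)^\alpha u(t,y)\ge c''r^{-\alpha}S .
\]
On $Q_{\rm late}$ we have $w=r$, and so $u\le r^{-\alpha}S$.
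\end{proof}

\subsection{Estimates for the controlled process}

In this subsection the constants depend only on the doubling constant, $\Psi$, $K$, $N$ and $T_0/\Psi(s_0)$. In case (S) they are therefore independent of $s_0$, and starting points are taken in $V_0$. By (G1), on any interval of length at most $iT_k$, where $i$ is an integer,
\begin{equation}\label{eq:hold}
 \PP\big(\text{range}\le(i+1)Ws_k\big)\ge(1-\delta)^{i+1}.
\end{equation}

\begin{lemma}\label{lem:reach}
There is $C_1$ with the following property. Let $\gamma$ be a path of length $|\gamma|$ from $z$ to $y\in V_k$. Let $t'$ be the end of a round of level $k$, with $t'-t\ge C_1(1+|\gamma|/s_k)T_k$. Then, with $\PP_{t,z}$-probability at least $\exp(-C_1(t'-t)/T_k)$, the process stays within $C_1s_k$ of $\gamma$ up to time $t'$, and $Z_{t'}$ is near $y$.
\end{lemma}

\begin{proof}
Run the process until the first end of a round after time $t+T_k$. By (G1) and (G2), with probability at least $1-(J_*+3)\delta\ge1/2$, its range is at most $(J_*+2)Ws_k$ and it is then near some node $x$. By Lemma \ref{lem:net}, $x$ is joined to $y$ by at most $C(1+|\gamma|/s_k)$ edges which stay within $Cs_k$ of $\gamma$. Use Lemma \ref{lem:steer} to cross one edge in each round, and then to stay near $y$ in the remaining rounds.
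\end{proof}

\begin{proposition}\label{prop:estimates}
There is $R_0\le Cs_0$ such that the controlled process has the following properties.
\begin{enumerate}
\item For $r\ge R_0$, the range on an interval of length $\Psi(r)$ exceeds $R$ with probability at most $Ce^{-cR/r}$.
\item {\rm(Ov)} holds for $r\ge R_0$.
\item {\rm(Hit)} holds for $r\ge\rho\ge R_0$, even with $B(x,5r/2)$ in place of $B(x,3r)$ and for $\Psi(r)/2\le t'-t\le5\Psi(r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) and (2), let $k$ be the first level with $s_k\ge r$. Then $s_k\le Cr$, and $T_k$ is comparable to $\Psi(r)$. Part (1) follows from \eqref{eq:tail}.

For (2), let $y\in V_k$ be within $2s_k$ of $x$. By Lemma \ref{lem:reach}, there is an end of a round $t''\le t+C\Psi(r)$ such that, from either starting point, with probability at least $c$ the process stays in $B(x,Cr)$ and is near $y$ at time $t''$. Apply (G4) and (G1) to the next gate. From any two points near $y$, the laws at time $t''+T_k$, killed outside a slightly larger ball, have a common minorant of mass $1-3\delta$. Integrate over pairs of points, and then use \eqref{eq:hold} to continue up to the time $t+C_2\Psi(r)$.

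We turn to (3). Let $L$ be a large constant. Let $y_i\in V_i$ be within $2s_i$ of $y$, and let $t_i$ be the last end of a round of level $i$ before time $t'-LT_i$. Thus
\[
 LT_i\le t'-t_i\le(L+J_*)T_i .
\]
Let $k$ be the largest level with $s_k\le a_0r$, where $a_0$ is a small constant chosen after $L$. We take $R_0\ge s_0/a_0$, so that $k$ exists. Superlinearity gives
\[
 (r/s_k)\,T_k\le C(s_k/r)^{\beta-1}\Psi(r)\le Ca_0^{\beta-1}\Psi(r).
\]
For small $a_0$, Lemma \ref{lem:reach} therefore applies on $[t,t_k]$ to the path from $z$ through $x$ and $y$ to $y_k$. Since $r/s_k$ is bounded, so is $(t_k-t)/T_k$. Hence the process is near $y_k$ at time $t_k$ with probability at least $c$.

Suppose that it is near $y_i$ at time $t_i$, with $i\ge1$. It is then within $4s_i$ of $y_{i-1}$, and $LT_i/2\le t_{i-1}-t_i\le CT_{i-1}$. For large $L$, Lemma \ref{lem:reach} applies at level $i-1$. So, with probability at least $c$, the process is near $y_{i-1}$ at time $t_{i-1}$.

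We stop this descent at a level $i\le k$ and use \eqref{eq:hold} on $[t_i,t']$. With probability at least $c^{\,k-i+2}$ we have $Z_{t'}\in B(y,C_4s_i)$, where $C_4$ does not depend on $a_0$. On this event the path stays within $2r+C_4s_k<5r/2$ of $x$. Enlarge $R_0$ so that $R_0\ge C_4s_0$, and take the largest $i\le k$ with $C_4s_i\le\rho$. Then $k-i\le C+\log_2(r/\rho)$, which proves (3).
\end{proof}

\section{Main results}

\subsection{Manifolds and graphs}

\begin{theorem}\textbf{\em (Harnack inequality by small perturbations)}\label{thm:small}
Let $X$ be a complete non-compact manifold of bounded geometry or an infinite graph of bounded degree, as in {\rm(M)} or {\rm(G)}. Let $\Psi(r)=r^2$, or more generally let $\Psi$ be a superlinear scale function with $\Psi(r)=r^2$ for $r\le1$. The following are equivalent.
\begin{enumerate}
\item $X$ is doubling.
\item For every $\epsilon\in(0,1/2]$ and $q\ge2$, there is an $(\epsilon,q)$-perturbation of the heat equation which satisfies $\PHI(\Psi)$.
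\item Some $(\epsilon,q)$-perturbation of the heat equation satisfies $\PHI(\Psi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). The generator of the controlled process is an $(\epsilon,q)$-perturbation. We check the hypotheses of Proposition \ref{prop:criterion}. We may assume $R_0\ge1$. Choose $R_1\ge3R_0$ with $\Psi(R_1)\ge2\Psi(R_0)$. For $r\le R_1$, both (Ov) and (Hit) follow from (L3). For $r>R_1$, Proposition \ref{prop:estimates} gives (Ov), and gives (Hit) when $\rho\ge R_0$. If $\rho<R_0$, use it to reach $B(y,R_0)$ at time $t'-\Psi(R_0)$. Then apply (L3) in $B(y,3R_0)\subset B(x,3r)$. This costs a factor $c\,\mu(B(y,\rho))$, which is bounded below by a constant times a power of $\rho$. After increasing $\alpha$, we obtain (Hit). This proves (2).

Clearly (2) implies (3). The implication from (3) to (1) is proved in Section \ref{ssec:necessity}.
\end{proof}

\begin{example}
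The connected sum $\R^3\#\R^3$ is doubling, but it carries non-constant bounded harmonic functions. The manifold $\R^3\#(\R\times S^2)$ is doubling as a metric space, but its volume is not doubling. The Vicsek tree and the Sierpi\'nski gasket and carpet graphs are doubling, but their random walks are subdiffusive. By \cite{Gri,SC,Del}, no time-independent bounded perturbation satisfies $\PHI(r^2)$ on any of these spaces. By Theorem \ref{thm:small}, arbitrarily small time-dependent ones do.
\end{example}

\begin{example}
On $\R^n$, every exponent $\beta>1$ is the large-scale Harnack exponent of an equation which is arbitrarily close to the heat equation.
\end{example}

\subsection{Geodesic spaces}

\begin{theorem}\textbf{\em (Characterization of the parabolic Harnack inequality)}\label{thm:geodesic}
Let $X$ be an unbounded complete geodesic metric space and let $\Psi$ be a scale function. The following are equivalent.
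\begin{enumerate}
\item There is a time-inhomogeneous diffusion on $X$ which satisfies $\PHI(\Psi)$.
\item $X$ is doubling and $\Psi$ is superlinear.
\end{enumerate}
In particular, $\PHI(r^\beta)$ can be achieved if and only if $X$ is doubling and $\beta>1$.
\end{theorem}

This theorem is proved in Sections \ref{ssec:limit} and \ref{ssec:necessity}.

\section{Estimates for time-dependent heat kernels}\label{sec:kernel}

The caloric functions of the processes above are H\"older continuous, by \eqref{eq:osc}. Their transition kernels satisfy Gaussian estimates, which we state without reference to a measure.

\begin{corollary}\textbf{\em (Two-sided Gaussian bounds)}
Let $X$ be doubling of type {\rm(M)} or {\rm(S)}, and let $\Psi(r)=r^2$. The diffusions constructed for Theorems \ref{thm:small} and \ref{thm:geodesic} satisfy, for all $x,y\in X$, $t\in\R$ and $T>0$,
\[
 c\exp\Big(-C\frac{d(x,y)^2}T\Big)\le P_{t,t+T}\big(x,B(y,\sqrt T)\big)\le C\exp\Big(-c\frac{d(x,y)^2}T\Big).
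\]
\end{corollary}

\begin{proof}
These diffusions satisfy (Hit). Let $i=1\vee\lceil d(x,y)^2/T\rceil$ and $r=\sqrt{T/i}$. Divide a geodesic from $x$ to $y$ into $i$ pieces of length at most $r$, and apply (Hit) $i$ times with $\rho=r$. This gives the lower bound.

By (Hit), for every $r>0$ the time $\sigma$ needed to move a distance $3r$ is at least $r^2$ with probability at least $c_1$. Hence $\EE e^{-\sigma/r^2}\le e^{-c'}$ for some $c'>0$. By the strong Markov property, the range in time $T$ is at least $R$ with probability at most
\[
 \exp\big(T/r^2-c'\lfloor R/(3r)\rfloor\big).
\]
If $d(x,y)\ge2\sqrt T$, take $R=d(x,y)/2$ and $r=6T/(c'R)$. Otherwise the upper bound is trivial.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:step}}

\subsubsection{Heuristics}
We instruct the process to follow shortest paths to the target in the graph of level $k-1$. This takes about $\lambda_k$ gates, and superlinearity leaves room for them among the $N$ available. A single error moves the process by $O(s_{k-1})$, which is negligible at level $k$. Two errors have probability of order $(N\delta)^2$, which is much smaller than $\delta$. So the error bound reproduces itself.

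\subsubsection{The proof}
Write $s=s_k$, $\sigma=s_{k-1}$ and $\lambda=s/\sigma$. Unless stated otherwise, nodes, gates, rounds and the word ``near'' refer to level $k-1$. For $z\in X$, let $v(z)$ be a nearest node.

Let $A$ be a $3s$-dense set, and let $f(v)=d_{k-1}(v,v(A))$. For each node $v$ with $f(v)>0$, choose a neighbor $g(v)$ with $f(g(v))=f(v)-1$. We consider concatenations of at most $N/J_*$ rounds in which the working gates give a positive parameter only to edges of the form $(v,g(v))$. The control $\Pi(A)$ is the one in which all these parameters equal $1$.

\medskip\noindent\textbf{STEP 1.} \emph{The good event.}
A gate which is run in full \emph{fails} in any of three cases: it does not end near a node; it starts near a node and does not end near a legal outcome; or it is calibrated, starts near a node, and does not end near the same node. By (G2), (G3) and Lemma \ref{lem:calibration}, each gate fails with conditional probability at most $5\delta$.

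Let $\mathcal G$ be the event that every gate has range at most $4W\sigma$ and at most one gate fails. By \eqref{eq:tail},
\[
 \PP(\mathcal G^c)\le N\delta^2+(5N\delta)^2\le\delta^{3/2}.
\]
Call a gate \emph{ordinary} if it is run in full, starts near a node, and does not fail. On $\mathcal G$ at most four gates are not ordinary: the first two, the one that fails, and its successor. Each of them moves $v(Z)$ by at most $(4W+4)\sigma$. So together they change $f(v(Z))$ by at most $\Delta:=80(4W+4)$. An ordinary gate either fixes $v(Z)$ or replaces it by $g(v(Z))$.

\medskip\noindent\textbf{STEP 2.} \emph{Proof of {\rm(P1)}.}
We work on $\mathcal G$. By Lemma \ref{lem:net}, the initial value of $f$ satisfies
\[
 f_0\le20\,d(z,A)/\sigma+80\le60\lambda+80 .
\]
The ordinary gates make at most $f_0+\Delta$ moves, each of length at most $6\sigma$. Hence the range is at most
\begin{equation}\label{eq:range}
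 6\sigma(f_0+\Delta)+5(4W+4)\sigma\le120\,d(z,A)+5000W\sigma\le120\,d(z,A)+\zeta s .
\end{equation}
This holds for every starting time and for all the controls under consideration.

Now run $\Pi(A)$ from time $0$. A round made of ordinary gates lowers $f$ by at least $1$, unless $f$ is already $0$. There are at least $100\lambda-4>f_0+\Delta$ such rounds, with one to spare. So $f$ vanishes at some time before the last round, and it is at most $\Delta$ afterwards. The process ends within $(6\Delta+4)\sigma\le\zeta s$ of $A$.

\medskip\noindent\textbf{STEP 3.} \emph{Proof of {\rm(P2)}.}
Let $A=V_k$, so that $v(A)=V_k$. Start at time $0$ within $\zeta s$ of $x\in V_k$. With probability at least $1-6N\delta$, the event $\mathcal G$ holds and no gate fails. Then all gates after the first are ordinary. By Step 2, just before the last gate the process is near a point of $V_k$, and by \eqref{eq:range} this point is $x$. Applying (G4) to the last gate, we see that any two such starting points give final laws within $\delta+12N\delta\le13N\delta=\delta^{3/4}$.

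\medskip\noindent\textbf{STEP 4.} \emph{Proof of {\rm(P3)}.}
Let $(j,\theta)$ be an instruction of level $k$. Form $A'$ from $V_k$ by replacing the tail of each level $k$ edge $e$ of color $j$ by $b_e(0)$. This set is $3s$-dense. Let $g$ be defined by $A'$. In the working gates of $\Pi(j,\theta)$, give the edge $(v,g(v))$ the parameter $\theta_e$ if $v$ is within $s/3$ of the tail of such an edge $e$. Give all other edges the parameter $0$. This control is continuous in $\theta$.

On $\mathcal G$, the range is at most $4Ks$ by \eqref{eq:range}. Start within $\zeta s$ of $x\in V_k$. Then $d(z,A')\le(\omega+\zeta)s$, so \eqref{eq:range} keeps the process within $2K\omega s$ of $x$.

If $x$ is not the tail of an edge with $\theta_e>0$, all parameters in this region vanish. Only the gates that are not ordinary change the node, and the process ends within $2\zeta s$ of $x$. If $x$ is the tail of $e$ and $\theta_e=1$, the parameters in this region are those of $\Pi(A')$. By Step 2 the process ends within $\zeta s$ of a point of $A'$, which can only be $b_e(0)$. \qed

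\subsection{Proof of Proposition \ref{prop:base}}

The idea is to create a small drift by oscillation. We first prescribe a time-periodic solution of the forward equation, and then solve for the coefficients.

\medskip\noindent\textbf{STEP 1.} \emph{A periodic perturbation with a prescribed invariant family.}
Let $\eta>0$ be small and $\kappa=\eta^2$. For each $1$-Lipschitz function $F\ge0$ we construct coefficients of period $1$ in time, and measures $\pi_t=\varphi_t\mu$, such that
\begin{equation}\label{eq:invariant}
 C^{-1}e^{-\kappa F}\le\varphi_t\le Ce^{-\kappa F},\qquad\pi_tP_{t,t'}=\pi_{t'} .
\end{equation}
The functions $m_t-1$ and $\sa_t-I$, and each of their derivatives, will be $O(\eta)$ uniformly in $F$. The coefficients at a point will depend continuously on the values of $F$ in a ball of fixed radius about it. Let $\psi_j(t)=\sqrt2\cos(2\pi jt)$ for $j\ge1$. These functions are orthonormal on $[0,1]$ and have mean zero.

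In case (M), bounded geometry provides a uniformly locally finite partition of unity $(\xi_i)$, with $\xi_i$ supported in a ball $B(p_i,1)$ and with uniformly bounded derivatives. It also provides finitely many bounded functions $\chi_j$, with bounded derivatives of all orders, such that $\sum_j|\nabla\chi_j|^2\ge1$. To obtain them, cut off normal coordinates on small balls and add up those with disjoint supports. The function $\tilde F=\sum_iF(p_i)\xi_i$ satisfies $|\tilde F-F|\le1$, and its derivatives of positive order are bounded. Put
\[
 h_t=e^{-\kappa\tilde F}\Big(1+\eta\sum_j\psi_j(t)\chi_j\Big),\qquad w_j=\nabla\chi_j-\kappa\chi_j\nabla\tilde F,\qquad v=\eta\nabla\tilde F .
\]
For small $\eta$ we have $\sum_j|w_j|^2\ge1/2$. Define
\[
 B_j=\frac{v\otimes w_j+w_j\otimes v-\langle v,w_j\rangle I}{\sum_i|w_i|^2},\qquad\sa_t=I+\sum_j\psi_j(t)B_j .
\]
Each $B_j$ is symmetric, and $\sum_jB_jw_j=v$. Since $\nabla h_t=e^{-\kappa\tilde F}\big(-\kappa\nabla\tilde F+\eta\sum_j\psi_jw_j\big)$, we get
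\begin{equation}\label{eq:noflux}
 \int_0^1\sa_t\nabla h_t\,dt=e^{-\kappa\tilde F}\big(-\kappa\nabla\tilde F+\eta v\big)=0 .
\end{equation}

In case (G), let $\tilde F=F$. A proper coloring gives a function $\chi:X\to[0,1]$ whose differences along edges are at least $c$ in absolute value. With $\nabla$ denoting the difference along an edge, put
\[
 h_t=e^{-\kappa F}(1+\eta\psi_1(t)\chi),\qquad\sa_t=1-\psi_1(t)\,\frac{\nabla(e^{-\kappa F})}{\eta\,\nabla(\chi e^{-\kappa F})} .
\]
The quotient is symmetric and is $O(\kappa/\eta)=O(\eta)$. Again $\int_0^1\sa_t\nabla h_t\,dt=0$.

In both cases, set
\[
 \varphi_t=e^{-\kappa\tilde F}+\int_0^t\dv(\sa_\tau\nabla h_\tau)\,d\tau,\qquad m_t=\varphi_t/h_t .
\]
By \eqref{eq:noflux}, $\varphi_t$ is periodic. Also $e^{\kappa\tilde F}\varphi_t-1$ is $O(\eta)$ with all its derivatives, and hence so is $m_t-1$. Finally, $\partial_t\varphi_t=\dv(\sa_t\nabla(\varphi_t/m_t))$. This is the forward equation of $L_t$, and $\varphi$ is a bounded solution, so \eqref{eq:invariant} holds.

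We fix $\eta$ so small that these coefficients are $(\epsilon,q)$-perturbations, also after the time cut-off in Step 4. From now on constants may depend on $\eta$, but not on $F$ or $s_0$.

\medskip\noindent\textbf{STEP 2.} \emph{A weighted inequality.}
Let $A$ be a non-empty $4$-separated set and $F=d(\cdot,A)$. Let $a(x)$ be a point of $A$ nearest to $x$, and let $u_y$ be the mean of $u$ on $B(y,2)$. We claim that
\begin{equation}\label{eq:weighted}
 \int|u(x)-u_{a(x)}|^2e^{-\kappa F(x)}\,d\mu(x)\le C\int|\nabla u|^2e^{-\kappa F}\,d\mu .
\end{equation}
Let $x_0=x,x_1,\dots,a(x)$ be points at unit steps along a geodesic, the last step possibly shorter. Then $F(x)\ge F(x_i)+i-1$. The Poincar\'e inequality on balls of bounded radius and the Cauchy--Schwarz inequality give
\begin{align*}
 |u_x-u_{a(x)}|^2e^{-\kappa F(x)}
 &\le C\sum_ie^{\kappa i/2}e^{-\kappa F(x)}\int_{B(x_i,C)}|\nabla u|^2\,d\mu\\
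 &\le C\sum_{i\ge0}e^{-\kappa i/2}\int_{B(x,i+C)}|\nabla u|^2e^{-\kappa F}\,d\mu .
\end{align*}
Integrate in $x$ and use \eqref{eq:poly}; the series $\sum_ie^{-\kappa i/2}(i+C)^D$ converges. The term $u(x)-u_x$ is handled directly by the local Poincar\'e inequality. This proves \eqref{eq:weighted}.

By \eqref{eq:poly}, $\int e^{-\kappa d(x,a)}d\mu(x)\le C$ for each $a$, and the balls $B(a,2)$, $a\in A$, are disjoint. Therefore \eqref{eq:weighted} also gives
\begin{equation}\label{eq:hardy}
 \int u^2e^{-\kappa F}\,d\mu\le C\int\big(|\nabla u|^2+\mathbf 1_{\{F\le2\}}u^2\big)e^{-\kappa F}\,d\mu .
\end{equation}

\medskip\noindent\textbf{STEP 3.} \emph{Attraction.}
Consider the periodic process associated with this $F$. Apply (L2) to $P_{\cdot,t'}(\cdot,E)$, integrate over $B(z,1)$ against $\pi_{t-1}$, and use \eqref{eq:invariant}. This gives
\begin{equation}\label{eq:dominate}
 P_{t,t'}(z,E)\le Ce^{\kappa F(z)}\pi_{t'}(E),\qquad t'\ge t+1 .
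\end{equation}
In particular, $|P_{t,t+1}f(z)|\le Ce^{\kappa F(z)/2}\|f\|_{L^2(\pi_{t+1})}$.

If $\partial_tu+L_tu=Uu$ with a bounded potential $U\ge0$, then the forward equation for $\varphi_t$ gives
\[
 \frac d{dt}\int u^2\,d\pi_t=\int(\partial_t+L_t)(u^2)\,d\pi_t\ge c\int\big(|\nabla u|^2+Uu^2\big)\,d\pi_t .
\]
First take $U=\mathbf 1_{\{F\le2\}}$ and terminal data $\mathbf 1_B$, where $B$ is a ball. By \eqref{eq:hardy}, the $L^2(\pi_t)$ norm of $u$ decays exponentially as $t$ decreases. With the Feynman--Kac formula we obtain $c_2>0$ such that, for $T\ge1$,
\begin{equation}\label{eq:attract}
 \PP_{t,z}\big(F(Z)>2\text{ on }[t,t+T],\ Z_{t+T}\in B\big)\le C\mu(B)^{1/2}e^{\kappa F(z)/2-c_2T}.
\end{equation}
Next let $A$ be a single point and $U=0$. Then $\pi_t$ has finite mass, $\int u\,d\pi_t$ is constant in time, and \eqref{eq:weighted} is a Poincar\'e inequality for $\pi_t$. The same argument applies to $u$ minus its mean. After decreasing $c_2$ if necessary, it gives
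\begin{equation}\label{eq:mix}
 \big\|P_{t,t+T}(z,\cdot)-\pi_{t+T}/\pi_{t+T}(X)\big\|_{TV}\le Ce^{\kappa F(z)/2-c_2T}.
\end{equation}

\medskip\noindent\textbf{STEP 4.} \emph{The pulls.}
Let $K=\max\{120,1+C_0/c_2\}$. Write $s=s_0$, $b=\zeta s/10$ and $T_*=\lceil4s/c_2\rceil+2$. For an $\omega s$-separated and $3s$-dense set $A$, let $\Pi(A)$ be the periodic perturbation for $F=d(\cdot,A)$ on $[0,T_*]$. We multiply $m_t-1$ and $\sa_t-I$ by a smooth cut-off in time, equal to $1$ on $[1,T_*-1]$ and to $0$ near the end points. Each event below has probability tending to $1$ as $s\to\infty$, uniformly in $A$ and in the starting data.

By (L1), the range is at most $b$ on each of the two end intervals. In between, the process agrees with the periodic one, started from a point $z'$ with $F(z')\le F(z)+b$. We follow the periodic process for a time $T_*$. By (L1) it stays in a ball $B$ of radius $Cs$, and its range on each unit time interval is at most $b$. By \eqref{eq:poly}, $\mu(B)\le Cs^D$.

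Put $T_1=(F(z')+b)/c_2\le T_*-2$. By \eqref{eq:attract}, the process reaches $\{F\le2\}$ within time $T_1$. By (L1), its range until then is at most $C_0T_1+b$. Restart it at the hitting time. By \eqref{eq:dominate}, at each later integer time step the probability of being in $B\cap\{F\ge b\}$ is at most $Cs^De^{-\kappa b}$. So $F(Z)<2b$ from the hitting time on. As $A$ is $\omega s$-separated, the process remains within $2b$ of a single point of $A$.

The total range is thus at most
\[
 (C_0/c_2)(F(z)+2b)+6b\le K(F(z)+\zeta s).
\]
If the starting time is $0$, the process ends within $3b\le\zeta s$ of $A$. This proves (P1) for large $s$.

For (P2), let $A=V_0$ and start near a node $x$. By (P1), the process stays in $B(x,s/3)$. There the coefficients are the same as for the set $\{x\}$. Applying \eqref{eq:mix} on $[1,T_*-1]$, we see that the total variation distance in (P2) tends to $0$ as $s\to\infty$.

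For (P3), form $A_\theta$ from $V_0$ by moving the tail $x$ of each edge $e$ of color $j$ a distance $\theta_e\omega s$ along a fixed geodesic towards $b_e(0)$. This set is $\omega s$-separated and $3s$-dense. Put $\Pi(j,\theta)=\Pi(A_\theta)$, which is continuous in $\theta$. By what was just proved, its range is at most $4Ks$. Started near a node $x$, it ends within $2K\omega s$ of $x$ and within $\zeta s$ of $A_\theta$. So it ends within $\zeta s$ of the point of $A_\theta$ that corresponds to $x$. This is (P3). \qed

\subsection{Proof of Theorem \ref{thm:geodesic}: existence}\label{ssec:limit}

Let $X$ be doubling of type (S) and let $\Psi$ be superlinear. Closed balls in $X$ are compact. Let $Z^i$ be the controlled process with $s_0=1/i$. Proposition \ref{prop:estimates} holds for all of these processes with the same constants, and $R_0\to0$.

For $f\in\mathcal C_{\rm c}(X)$, the functions $(t,t',z)\mapsto P^i_{t,t'}f(z)$ are asymptotically equicontinuous. For $t<t'$, equicontinuity in $(t,z)$ follows from \eqref{eq:osc}, which is valid down to the scale $R_0$. Equicontinuity in $t'$, and at $t=t'$, follows from Proposition \ref{prop:estimates}(1). That estimate also shows that the kernels are tight, and that $P^i_{t,t'}f$ is uniformly small far from the support of $f$. By the Arzel\`a--Ascoli theorem, a subsequence converges, uniformly in $z$ and locally uniformly in the times, to a conservative Feller transition function $P_{t,t'}$.

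By Proposition \ref{prop:estimates}(1), for each fixed $R>0$,
\[
 \lim_{r\to0}\ \limsup_{i\to\infty}\ \sup_{t,z}\ \frac1{\Psi(r)}\,\PP^i_{t,z}\big(\text{range on }[t,t+\Psi(r)]>R\big)=0 .
\]
Hence, for starting points $z_i\to z$, the laws of the paths are tight in Skorokhod space and their limits are carried by continuous paths (see \cite[Chapter 3]{EK}). They converge to the law of the Markov process $Z$ with transition function $P_{t,t'}$. This process has continuous paths, and it is strong Markov by the Feller property.

The event that the path stays in a closed ball and ends in a closed ball is closed. So Proposition \ref{prop:estimates}(3), applied with $\rho/2$, gives (Hit) for $Z$ at all scales. For (Ov), the common minorants $\nu_i$ have mass $c_0$ and are supported in a fixed compact ball $\overline B$. Let $\nu$ be a weak limit point, and let $t'$ be the final time in (Ov). For continuous $\phi\ge0$ and either starting point, the portmanteau theorem gives
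\begin{align*}
 \int\phi\,d\nu&\le\limsup_i\EE\big[\phi(Z^i_{t'});\,Z^i\text{ stays in }\overline B\big]\\
 &\le\EE\big[\phi(Z_{t'});\,Z\text{ stays in }\overline B\big].
\end{align*}
Thus (Ov) holds for $Z$ with $C_3+1$ in place of $C_3$. Proposition \ref{prop:criterion} gives $\PHI(\Psi)$. \qed

\subsection{Proof of Theorems \ref{thm:small} and \ref{thm:geodesic}: necessity}\label{ssec:necessity}

Suppose that $\PHI(\Psi)$ holds, and let $\rho>0$ (with $\rho>2$ in case (G)).

\medskip\noindent\textbf{STEP 1.} \emph{A lower bound along chains.}
Fix $t'$ and $y$. For $t<t'$, let $u(t,z)$ be the probability of staying in $B(y,4\rho)$ during $[t,t']$. For $t\ge t'$, put $u=1$. This function is caloric on $\R\times B(y,4\rho)$. The Harnack inequality gives
\begin{equation}\label{eq:stay}
 u(t'-3\Psi(\rho),y)\ge1/H .
\end{equation}
Let $y=y_0,\dots,y_l=x$ satisfy $d(y_i,y_{i+1})<\rho$, and let $U$ be a ball containing all the balls $B(y_i,4\rho)$. The function $P^U_{t,t'}(z,B(y,4\rho))$ is caloric on $(-\infty,t')\times U$. Starting from \eqref{eq:stay}, apply the Harnack inequality with radius $\rho$ at the centers $(t'-(3i+\frac92)\Psi(\rho),y_i)$ in turn. We obtain
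\begin{equation}\label{eq:chain}
 P^U_{t,\,t+3(l+1)\Psi(\rho)}\big(x,B(y,4\rho)\big)\ge H^{-l-1}\qquad\text{for all }t .
\end{equation}

\medskip\noindent\textbf{STEP 2.} \emph{Doubling.}
Every $y\in B(x,20\rho)$ is joined to $x$ by such a chain with $l=40$. If $y$ runs through a $10\rho$-separated set, the balls $B(y,4\rho)$ are disjoint. By \eqref{eq:chain}, such a set has at most $H^{41}$ points. So $X$ is doubling. In case (G), small radii are covered by the degree bound.

\medskip\noindent\textbf{STEP 3.} \emph{Superlinearity.}
Let $Z$ be a diffusion on a space of type (S). Let $\Theta(r)$ be the infimum, over all $(t,x)$, of the mean time needed to leave $B(x,r)$ from $(t,x)$. By \eqref{eq:stay}, $\Theta\ge c\Psi$. Since $X$ is unbounded and geodesic, \eqref{eq:chain} shows that, from any point of $B(x,r)$, the process leaves this ball within time $C\Psi(r)$ with probability at least $c$. Hence $\Theta\le C\Psi$.

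Start at $(t,x)$ and put $\sigma_0=t$. Let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which the process is at distance $r$ from $Z_{\sigma_i}$. Let $E_i$ be the event that it stays within distance $9r$ of $x$ up to time $\sigma_i$. On $E_i$, it does not leave $B(x,10r)$ before time $\sigma_{i+1}$. The events $E_0,\dots,E_9$ have probability one.

Choose $y$ with $d(x,y)=4r$, and apply \eqref{eq:chain} with $\rho=r/8$. With probability at least $c>0$, the process makes ten trips between $B(x,r/2)$ and $B(y,r/2)$ without leaving $B(x,9r)$. Each trip has diameter at least $3r$, so it contains one of the times $\sigma_i$, $i\ge1$, in its interior. Thus $\PP(E_{10})\ge c$. By the strong Markov property,
\[
 \Theta(10r)\ge(10+c)\,\Theta(r).
\]
Iterating, and using that $\Theta$ is comparable to $\Psi$, we see that $\Psi$ is superlinear with $\beta=\log(10+c)/\log10>1$. \qed

\section{Appendix}\label{sec:appendix}

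\subsection{Remarks on earlier work}

With respect to the fixed measure $\mu$, the operator of Theorem \ref{thm:small} corresponds to the non-symmetric form
\[
 \mathcal E_t(f,g)=\int\langle\sa_t\nabla f,\nabla(g/m_t)\rangle\,d\mu ,
\]
which has a small first order term. For such forms, the Harnack constant in \cite{LSC} depends on an upper bound for the radius, as it must in general. Theorem \ref{thm:small} shows that such a term can also create a global Harnack inequality where the reference form has none.

It is known that a moving measure can destroy regularity. Huang and Kumagai \cite{HK} showed that Gaussian bounds are not stable for constant speed and discrete time walks among uniformly elliptic time-dependent conductances; see also \cite{ABGK}. Chen and Safonov \cite{CS} showed that the Harnack inequality can fail when a measurable weight multiplies the time derivative. Dembo, Huang and Zheng \cite{DHZ} recovered it for increasing vertex weights, assuming volume doubling and the Poincar\'e inequality. We know of no earlier result in which a time-dependent perturbation produces the inequality on a general doubling space.

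The motion of the measure is essential to our construction. If $m_t$ does not depend on $t$, then on $\R^n$ every $(\epsilon,q)$-perturbation satisfies $\PHI(r^2)$ by \cite{Stu}, so no other exponent occurs. We make no claim about time-independent non-symmetric forms, or about forms that preserve a prescribed measure. Kumagai \cite{Kum} constructed a family of self-similar non-symmetric diffusions on the Sierpi\'nski gasket.

Theorem \ref{thm:geodesic} is an analogue for diffusions of the theorem of Vol'berg and Konyagin \cite{VK}, which provides a doubling measure on every compact doubling space. For symmetric diffusions, Barlow and Murugan \cite{BM} showed that even the elliptic Harnack inequality implies metric doubling. Murugan \cite{Mur} characterized the possible volume and scale functions when the space is constructed along with the diffusion. In our theorem the space is given.

\subsection{Remarks on the methods}

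Simulating each scale by the one below, so that isolated errors are harmless, is an idea from the reliable cellular automata of G\'acs \cite{Gacs}. The production of a drift by small oscillations is the principle of Brownian ratchets \cite{Rei}. Proposition \ref{prop:criterion} follows the growth argument of Krylov and Safonov \cite{KS}, in the coupling form used by Barlow and Bass \cite{BB}. Extending a solution by a constant, as in \eqref{eq:stay}, is a standard device; it is used for instance in \cite{LSC}. The calibration in Lemma \ref{lem:calibration} is a version of the Poincar\'e--Miranda theorem.

\end{document}
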